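\documentclass[12pt,a4paper]{article}
\usepackage{latexsym,amsmath,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\G{{\cal G}}
\def\Dif{{\rm Diff}^{1+\alpha}(S^2)}
\def\Difp{{\rm Diff}^{1+\alpha}_+(S^2)}
\def\inte{\mathop{\rm int}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\def\proof{\noindent{\it Proof:\ }}
\def\fin{\hfill$\Box$\medskip}

\title{\Large\bf Periodic groups of area preserving diffeomorphisms of $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a finitely generated group of area preserving
$C^{1+\alpha}$ diffeomorphisms of the sphere. We prove that $\G$ is
finite if each of its elements has finite order, with no bound assumed
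on the orders. This completes the solution of the Burnside problem for
area preserving diffeomorphisms of closed surfaces. More generally, if
$\G$ preserves the orientation and no element has a saddle, then a
sequence of conjugates of the action converges to an action by
rotations. Finally, such a group embeds in $SO(3)$ when its non trivial
elements have at most two fixed points.
\end{abstract}

\section{Introduction}

A group is called periodic when all its elements have finite order. In
1902 Burnside asked whether a finitely generated periodic group must be
finite. Schur proved that it must be if the group is linear over $\C$,
and Golod later found infinite examples. The same question for groups
of transformations of a compact manifold, usually attributed to Ghys
and to Farb, is known as the Burnside problem for diffeomorphism
groups.

For germs at a fixed point the answer comes from an average. In
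Brochero Mart\'{\i}nez \cite[\S 3]{Br}, a finite group of germs is
linearized by averaging, the linear part is shown to be injective on
every periodic group, and the theorem of Schur gives finiteness (see
also Pereira \cite{Pe}). Cantat \cite{Ca} obtained the same answer for
birational transformations of the plane.

For closed orientable surfaces of genus at least two the problem was
solved by Guelman and Liousse \cite{GL2}, who also treated the torus
when there is an invariant probability measure \cite{GL1}. On the
sphere there are partial results of Rebelo and Silva \cite{RS} and of
Conejeros \cite{Co}. The strongest result that we know for area
preserving diffeomorphisms is due to Hurtado, Kocsard and
Rodr\'{\i}guez Hertz \cite{HKR}: a finitely generated group of smooth
area preserving diffeomorphisms of $S^2$ is finite if the orders of its
elements are {\it uniformly bounded}.

In this work we remove the bound on the orders. We follow the plan of
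\cite{Br}: average, obtain a linear representation with no torsion in
its kernel, and apply the theorem of Schur. Since there is no fixed
point, a limit of conjugates of the action takes the place of the
linear part.

Section 2 contains the definitions and the known theorems that we use.
In section 3 we show that, in the absence of saddles, derivatives grow
subexponentially if Jacobians do. In section 4 we construct the linear
representation.

\medskip
{\bf Theorem \ref{lin}} {\it Let $\G<\Difp$ be finitely generated and
area preserving. If no element of $\G$ has a saddle, then there exist a
homomorphism $\rho:\G\to SO(3)$ and quasiconformal homeomorphisms
$\varphi_n$ of $S^2$ such that, for every $g\in\G$, the maps
$\varphi_n g\varphi_n^{-1}$ converge uniformly to $\rho(g)$ and their
dilatations tend to $1$.}
\medskip

In section 5 we prove the main result.

\medskip
{\bf Theorem \ref{burnside}} {\it A finitely generated periodic group
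$\G<\Dif$ is finite if and only if its Jacobian is subexponential. In
particular, every finitely generated periodic group of area preserving
$C^{1+\alpha}$ diffeomorphisms of $S^2$ is finite.}
\medskip

Together with \cite{GL1,GL2}, this settles the area preserving problem
on every closed surface.

Finally, in section 6 we allow elements of infinite order. The result
is in the spirit of the theorems of H\"older and Solodov on groups
acting on the line with few fixed points.

\medskip
{\bf Theorem \ref{two}} {\it Let $\G<\Difp$ be finitely generated and
area preserving. If every element other than the identity has at most
two fixed points, then $\G$ is isomorphic to a subgroup of $SO(3)$.}
\medskip

Franks and Handel \cite{FH} conjectured the Tits alternative for
analytic area preserving diffeomorphisms of surfaces and proved a
special case. Combining it with theorem \ref{two}, we obtain the
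conjecture on $S^2$ for all groups whose elements have zero entropy.

The use of Katok's closing lemma in section 3, and the idea of
uniformizing an almost invariant metric, come from \cite{HKR}. The
model for the latter is the theorem of Sullivan \cite{Su} and Tukia
\cite{Tu} on uniformly quasiconformal groups. Two steps allow us to
dispense with the bound on the orders. In lemma \ref{metric} we average
over the unit ball of an extremal norm, so that no information on the
growth of $\G$ is needed. The norm is of the kind introduced by Rota
and Strang \cite{RoS}, and the average is a form of the Binet--Legendre
construction \cite{MT}. In lemma \ref{normal} we find a normalization
that keeps the conjugates from degenerating. It is an analogue of
Serre's lemma on elliptic isometries of trees \cite{Se}.

\section{Preliminaries}

We identify the unit sphere $S^2\subset\R^3$ with $\C\cup\{\infty\}$,
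so that $SO(3)<PSL(2,\C)$. Norms and determinants refer to the round
metric, whose area form is $\omega$. Fix $0<\alpha<1$. Let $\Dif$
denote the group of $C^{1+\alpha}$ diffeomorphisms, and $\Difp$ the
subgroup that preserves the orientation. A group is {\bf area
preserving} if it preserves a measure with smooth positive density. A
{\bf saddle} of $g$ is a fixed point at which the eigenvalues of $Dg$
satisfy $|\mu_1|<1<|\mu_2|$.

For a finitely generated group $\G$ we fix a finite symmetric
generating set $S$ and write $|g|$ for the word length.

\begin{defi} A function $c:\G\to(0,\infty)$ is called {\bf
subexponential} if, for every $\varepsilon>0$, we have
$c(g)\le e^{\varepsilon|g|}$ for all but finitely many $g\in\G$.
\end{defi}

This does not depend on $S$, and it passes to finitely generated
subgroups. We apply it to the Jacobian, the derivative and the
dilatation,
$$J(g)=\max_x|\det Dg(x)|,\qquad L(g)=\max_x\|Dg(x)\|,$$
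$$K(g)=\max_x\|Dg(x)\|\,\|Dg(x)^{-1}\|\le L(g)L(g^{-1}).$$
If $\G$ is area preserving then $J$ is bounded. If $J$ is
subexponential then, since $|\det Dg(x)|\ge J(g^{-1})^{-1}$, for each
$\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{jac}
\bigl|\log|\det Dg(x)|\bigr|\le\varepsilon|g|+C_\varepsilon
\quad\hbox{for all } g\in\G,\ x\in S^2.
\end{equation}

\begin{defi} A closed topological disc $D\subset S^2$ is called a {\bf
trapping disc} of a homeomorphism $g$ if $g(D)\subset\inte D$.
\end{defi}

Having a trapping disc is invariant under conjugation and open for
uniform convergence. A homeomorphism of finite order has none, because
$g^n(D)\subset\inte D$ for all $n\ge1$. An area preserving
homeomorphism has none, because $\inte D\setminus g(D)$ is open and non
empty.

We use two facts on quasiconformal maps, which are always assumed to
preserve the orientation (see \cite{LV} and \cite{GM}). Recall that the
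$1$-quasiconformal homeomorphisms of $S^2$ are the elements of
$PSL(2,\C)$.

\begin{teo}[Measurable Riemann mapping theorem]\label{riemann}
Let $Q$ be a continuous Riemannian metric on $S^2$. There exists a
quasiconformal homeomorphism $\varphi$ of $S^2$ that carries the
conformal class of $Q$ to the round one almost everywhere. In
particular, if $g$ is an orientation preserving $C^1$ diffeomorphism
with dilatation at most $K$ with respect to $Q$, then
$\varphi g\varphi^{-1}$ is $K$-quasiconformal.
\end{teo}

\begin{teo}[Convergence property]\label{conv}
Every sequence of $K$-quasiconformal homeomorphisms of $S^2$ has a
subsequence for which one of the following holds.
\begin{itemize}
\item[a)] It converges uniformly to a $K$-quasiconformal homeomorphism.
\item[b)] There exist points $a,b\in S^2$, possibly equal, such that it
converges to the constant $b$ uniformly on compact subsets of
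$S^2\setminus\{a\}$.
\end{itemize}
\end{teo}

The next statement is the closing lemma of \cite[\S 3]{Ka} combined
with Poincar\'e recurrence.

\begin{teo}[Katok]\label{katok}
Let $F$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold and $m$
an ergodic invariant probability measure with no zero Lyapunov
exponent. Then every neighborhood of the support of $m$ contains a
hyperbolic periodic orbit of $F$.
\end{teo}

\begin{teo}[Schur]\label{schur}
A finitely generated periodic subgroup of $GL(n,\C)$ is finite.
\end{teo}

\section{Growth of derivatives}

The argument of this section is the one used in \cite{HKR} for periodic
groups. We include it because we need it under weaker hypotheses.

\begin{prop}\label{growth}
Let $\G<\Difp$ be finitely generated, with subexponential Jacobian. If
no element of $\G$ has a saddle, then $L$ and $K$ are subexponential.
\end{prop}

\proof It is enough to treat $L$. Suppose that there exist $\lambda>0$,
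elements $g_k$ with $n_k=|g_k|\to\infty$, and unit vectors $v_k$ such
that $\|Dg_k\,v_k\|\ge e^{\lambda n_k}$.

We first realize all the words in $S$ by a single diffeomorphism. Let
$f$ be a smooth diffeomorphism of $S^2$ with a hyperbolic horseshoe
$\Lambda$, divided into disjoint compact sets $\Lambda_s$, $s\in S$,
such that the itinerary conjugates $f|_\Lambda$ to the shift on $S^\Z$.

For each $s\in S$ there is an isotopy $s_t$, with $s_0=id$ and $s_1=s$,
that is of class $C^{1+\alpha}$ in $(t,x)$. Indeed, take a smooth
diffeomorphism $s'$ that is $C^1$ close to $s$. It is smoothly isotopic
to the identity by \cite{Sm}, and it is joined to $s$ by the radial
projections of $(1-t)s'+ts$. Concatenate the two paths, making them
stationary near the junction.

Choose smooth functions $\chi_s:S^2\to[0,1]$ with disjoint supports,
with $\chi_s=1$ on an open neighborhood $U_s$ of $\Lambda_s$. Define
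$$F(z,x)=\bigl(f(z),s_{\chi_s(z)}(x)\bigr)\quad\hbox{if } z\in
{\rm supp}\,\chi_s,$$
and $F(z,x)=(f(z),x)$ for all other $z$. This is a $C^{1+\alpha}$
diffeomorphism of $S^2\times S^2$. On $U_s\times S^2$ it is the product
$f\times s$, so its derivative there is block diagonal.

On the compact space $\Lambda\times T^1S^2$ consider the continuous
maps
$$\hat F(z,v)=\Bigl(f(z),\frac{Ds\,v}{\|Ds\,v\|}\Bigr),\qquad
u(z,v)=\log\|Ds\,v\|\qquad(z\in\Lambda_s).$$
Take $z_k\in\Lambda$ whose itinerary begins with the letters of a
shortest word for $g_k$, in the order in which they are applied. The
mean of $u$ over the first $n_k$ points of the orbit of $(z_k,v_k)$ is
at least $\lambda$. A weak limit of the uniform measures on these
segments is invariant. Passing to an ergodic component, we obtain an
ergodic measure $\hat m$ with $\int u\,d\hat m\ge\lambda$.

Let $m$ be the projection of $\hat m$ to $\Lambda\times S^2$. It is
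ergodic for $F$. Its two exponents along the first factor are non zero,
because $\Lambda$ is hyperbolic. Let $\lambda_1\ge\lambda_2$ be the
exponents along the second factor. The ergodic theorem applied to $u$
gives $\lambda_1\ge\lambda$, and (\ref{jac}) gives
$\lambda_1+\lambda_2=0$. Thus no exponent of $m$ is zero.

By theorem \ref{katok}, $F$ has a hyperbolic periodic point $(z,x)$
whose orbit lies in $\bigcup_sU_s\times S^2$. If $n$ is its period,
then $F^n=f^n\times g$ near $(z,x)$ for some $g\in\G$. Hence $g(x)=x$,
and $Dg(x)$ has no eigenvalue of modulus $1$. Applying (\ref{jac}) to
the powers of $g$ we get $\det Dg(x)=1$. Therefore $x$ is a saddle of
$g$, a contradiction.\fin

\section{Linearization}

We begin by making the generators almost conformal.

\begin{lem}\label{metric}
Let $\G<\Difp$ be finitely generated, with $K$ subexponential. For
every $\varepsilon>0$ there exists a quasiconformal homeomorphism
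$\varphi$ such that $\varphi s\varphi^{-1}$ is
$e^{4\varepsilon}$-quasiconformal for all $s\in S$.
\end{lem}

\proof Put $A_g(x)=Dg(x)/\sqrt{\det Dg(x)}$. These linear maps preserve
$\omega$ and satisfy
$$A_{gh}(x)=A_g(h(x))A_h(x),\qquad \|A_g(x)\|\le K(g)^{1/2}.$$
For $v\in T_xS^2$ define
$$N_x(v)=\sup_{g\in\G}e^{-\varepsilon|g|}\|A_g(x)v\|.$$
The term $g=id$ equals $\|v\|$. Outside a finite subset of $\G$, which
does not depend on $(x,v)$, every term is at most $\|v\|$. So $N$ is
the maximum of finitely many continuous fields of norms, and is itself
a continuous field of norms. Since $\bigl||gs|-|g|\bigr|\le1$ for
$s\in S$, we have
$$e^{-\varepsilon}N_x(v)\le N_{s(x)}(A_s(x)v)\le
e^{\varepsilon}N_x(v).$$
In terms of the unit ball $B_x$ of $N_x$, this says
\begin{equation}\label{balls}
e^{-\varepsilon}B_x\subset A_s(x)^{-1}B_{s(x)}\subset
e^{\varepsilon}B_x.
\end{equation}

Now average over this ball:
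$$Q_x(v)=\int_{B_x}\omega_x(v,w)^2\,dw,$$
where $dw$ is the Lebesgue measure on $T_xS^2$ given by $\omega_x$.
This is a positive definite quadratic form that depends continuously on
$x$. As $A_s(x)$ preserves $\omega$ and $dw$,
$$Q_{s(x)}(A_s(x)v)=\int_{A_s(x)^{-1}B_{s(x)}}\omega_x(v,w)^2\,dw.$$
The integral over $tB_x$ equals $t^4Q_x(v)$, so (\ref{balls}) gives
$$e^{-4\varepsilon}Q_x(v)\le Q_{s(x)}(A_s(x)v)\le
e^{4\varepsilon}Q_x(v).$$
Thus the singular values of $A_s(x)$ with respect to $Q$ lie in
$[e^{-2\varepsilon},e^{2\varepsilon}]$, and the dilatation of $s$ with
respect to $Q$ is at most $e^{4\varepsilon}$. The lemma follows from
theorem \ref{riemann}.\fin

We are still free to compose $\varphi$ with a M\"obius transformation.
For a closed round disc $D$ write $D^*=S^2\setminus\inte D$.

\begin{defi} A closed round disc $D$ is called {\bf absorbing} for a
homeomorphism $g$ if $g(D^*)\subset\inte D$.
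\end{defi}

Put $D_a=\{|z-a|\le\frac12\}$ for $a\in\C$, and
$D_\infty=\{|z|\ge2\}\cup\{\infty\}$. Every point $a\in S^2$ lies in
the interior of $D_a$.

\begin{lem}\label{normal}
Let $\Gamma$ be a group of homeomorphisms of $S^2$, none of which has a
trapping disc, and let $E\subset\Gamma$ be finite. Then there exists
$M\in PSL(2,\C)$ such that no disc $D_a$, $a\in S^2$, is absorbing for
an element of $MEM^{-1}$.
\end{lem}

\proof First, if $D$ is absorbing for $g\in\Gamma$ and $D'$ is
absorbing for $h\in\Gamma$, then $D\cap D'\ne\emptyset$. Otherwise
$D\subset(D')^*$ and $D'\subset D^*$, so that
$$gh(D)\subset g(D')\subset\inte D,$$
and $D$ is a trapping disc of $gh$.

The identity has no absorbing disc, so we may assume that $E$ contains
an element $g\ne id$. After a M\"obius conjugation we have
$g(\infty)\ne\infty$, and then $\{|z|\le R\}$ is absorbing for $g$ when
$R$ is large.

Let $r$ be the infimum of the Euclidean radii of the discs
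$D\subset\C$ that are absorbing for some element of $E$. We claim that
$r>0$. A disc $D$ of small Euclidean radius has small spherical
diameter, wherever its center is. By uniform continuity the same holds
for $h^{-1}(D)$, $h\in E$. Hence $h^{-1}(D)$ cannot contain $D^*$, and
the claim follows.

Choose one of these absorbing discs with radius less than $2r$, and
conjugate by an affine map that sends it to the closed unit disc. Now
every disc in $\C$ that is absorbing for an element of $E$ has radius
greater than $\frac12$. This excludes $D_a$ for $a\in\C$. The disc
$D_\infty$ is excluded because it is disjoint from the unit disc, which
is absorbing.\fin

\begin{prop}\label{limit}
Let $\G<\Difp$ be finitely generated. Suppose that $K$ is
subexponential and that no element of $\G$ has a trapping disc. Then
there exist a homomorphism $\rho:\G\to SO(3)$ and quasiconformal
homeomorphisms $\varphi_n$ such that, for every $g\in\G$, the maps
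$\varphi_ng\varphi_n^{-1}$ converge uniformly to $\rho(g)$ and their
dilatations tend to $1$.
\end{prop}

\proof Let $\varphi_n$ be given by lemma \ref{metric} with
$\varepsilon=1/n$, and write $\rho_n(g)=\varphi_ng\varphi_n^{-1}$. The
dilatation of $\rho_n(g)$ is at most $e^{4|g|/n}$, and it does not
change if $\varphi_n$ is followed by a M\"obius transformation. So by
lemma \ref{normal} we may assume that no $D_a$ is absorbing for any
$\rho_n(s)$, $s\in S$.

Fix $s\in S$, and suppose that a subsequence of $\rho_n(s)$ satisfies
b) of theorem \ref{conv}, with points $a,b$. If $a\ne b$, a small
closed disc centered at $b$ is a trapping disc of $\rho_n(s)$ for large
$n$ in the subsequence. If $a=b$, the compact set $D_a^*$ is eventually
sent into $\inte D_a$, that is, $D_a$ is absorbing. Both cases are
impossible.

Hence, along a subsequence, $\rho_n(s)$ converges uniformly for every
$s\in S$. The limit is a homeomorphism with dilatation less than any
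given number greater than $1$, so it is a M\"obius transformation.
Composition is continuous for uniform convergence and $S$ is symmetric.
It follows that $\rho_n(g)$ converges for all $g\in\G$, and that the
limit $\rho_\infty:\G\to PSL(2,\C)$ is a homomorphism.

No element of $\rho_\infty(\G)$ is conjugate to $z\mapsto\kappa z$ with
$|\kappa|\ne1$, since such a map has a trapping disc. A subgroup of
$PSL(2,\C)$ without such elements is conjugate into $SO(3)$ or fixes a
point of $S^2$ (see \cite[\S 5.1]{Be}). In the first case we finish
with one more conjugation. In the second we may write
$$\rho_\infty(g)(z)=\kappa_gz+b_g,\qquad|\kappa_g|=1.$$
Conjugation by $z\mapsto z/k$ gives $z\mapsto\kappa_gz+b_g/k$, which
converges uniformly on $S^2$ to the rotation $\rho(g)(z)=\kappa_gz$.
Then the maps $\frac1k\varphi_{n_k}$ have the required properties if
$n_k$ grows fast enough.\fin

\begin{teo}\label{lin}
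Let $\G<\Difp$ be finitely generated and area preserving. If no element
of $\G$ has a saddle, then there exist a homomorphism
$\rho:\G\to SO(3)$ and quasiconformal homeomorphisms $\varphi_n$ of
$S^2$ such that, for every $g\in\G$, the maps
$\varphi_n g\varphi_n^{-1}$ converge uniformly to $\rho(g)$ and their
dilatations tend to $1$.
\end{teo}

\proof The Jacobian is bounded and there are no trapping discs, so
propositions \ref{growth} and \ref{limit} apply.\fin

Observation: The limit cannot in general be replaced by a conjugacy.
The ergodic diffeomorphisms with two periodic points given by the
method of Anosov and Katok \cite{AK} show this already for $\G=\Z$.

\section{Finite groups}

A germ of finite order with trivial linear part is the identity. The
next lemma is the corresponding fact for $\rho$. It is a case of
Newman's theorem \cite{Ne}, and we prove it with the same average that
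is used for germs.

\begin{lem}\label{kernel}
Let $g\ne id$ be an orientation preserving $C^1$ diffeomorphism of
$S^2$ of finite order. Then no sequence of topological conjugates of
$g$ converges uniformly to the identity.
\end{lem}

\proof Suppose that such a sequence exists. Replacing $g$ by a power,
we may assume that its order is a prime $p$. There is a homeomorphism
$\varphi$ such that $|\varphi\circ g^j-\varphi|<\frac14$ for
$0\le j<p$, with the norm of $\R^3$. Choose a smooth map
$\psi:S^2\to\R^3$ with $|\psi-\varphi|<\frac14$, and put
$$P=\frac1p\sum_{j=0}^{p-1}\psi\circ g^j,\qquad h=\frac P{|P|}.$$
Since $|P-\varphi|<\frac12$, the map $h:S^2\to S^2$ is well defined, of
class $C^1$, and homotopic to $\varphi$. So $\deg h=\pm1$. Moreover
$h\circ g=h$.

Let $y$ be a regular value of $h$. Then $g$ permutes the finite set
$h^{-1}(y)$ and preserves the sign of $\det Dh$ on it. If it fixed no
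point of this set, $p$ would divide $\deg h$. So $g$ fixes some
$x\in h^{-1}(y)$. As $h$ is injective near $x$, we get $g=id$ near $x$.

The set of fixed points where $Dg=I$ is therefore non empty, and it is
closed. It is also open. Indeed, in a chart centered at such a point
the map $\sum_{j=0}^{p-1}g^j$ is invariant under $g$ and has derivative
$pI$, which forces $g=id$ nearby. Hence $g=id$ on $S^2$, a
contradiction.\fin

\begin{teo}\label{burnside}
A finitely generated periodic group $\G<\Dif$ is finite if and only if
its Jacobian is subexponential. In particular, every finitely generated
periodic group of area preserving $C^{1+\alpha}$ diffeomorphisms of
$S^2$ is finite.
\end{teo}

\proof $(\Rightarrow)$ Every positive function on a finite group is
subexponential.

$(\Leftarrow)$ The subgroup that preserves the orientation has index at
most two, so it is finitely generated, and we may assume $\G<\Difp$. An
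element of finite order has neither a saddle nor a trapping disc. By
proposition \ref{growth}, $K$ is subexponential, and proposition
\ref{limit} gives a homomorphism $\rho:\G\to SO(3)$. It is injective by
lemma \ref{kernel}. Thus $\G$ is a finitely generated periodic linear
group, and it is finite by theorem \ref{schur}.\fin

\begin{coro}
Let $\Sigma$ be a closed connected surface. Every finitely generated
periodic group of area preserving $C^{1+\alpha}$ diffeomorphisms of
$\Sigma$ is finite.
\end{coro}

\proof If $\Sigma$ is not orientable, the orientation preserving lifts
to the orientation cover form an isomorphic group. So assume that
$\Sigma$ is orientable. The sphere is theorem \ref{burnside}. A
finitely generated periodic group of homeomorphisms is finite if the
genus is at least two \cite{GL2}, and also if the genus is one and the
group preserves a probability measure \cite{GL1}.\fin

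\begin{coro}
Let $\G<\Difp$ be an infinite, periodic, area preserving group. Then
$\G$ has a subgroup of index at most two that is isomorphic to a
subgroup of $\Q/\Z$.
\end{coro}

\proof By theorem \ref{burnside} and its proof, $\G$ is the directed
union of its finite subgroups $H$ of order greater than $60$, and each
of them embeds in $SO(3)$. So $H$ is cyclic or dihedral, and its
elements of order greater than two generate a cyclic subgroup $C_H$ of
index at most two. Clearly $H\subset H'$ implies $C_H\subset C_{H'}$.
The union of the $C_H$ has index at most two. It is periodic and
locally cyclic, hence isomorphic to a subgroup of $\Q/\Z$.\fin

Observation: The hypothesis on the Jacobian is used only in proposition
\ref{growth}, where it excludes a measure with exactly one zero
exponent along the fibers. We do not know how to exclude such a measure
for an arbitrary periodic group. The Burnside problem for general
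diffeomorphisms of $S^2$, and for homeomorphisms, is not settled here.

\section{Groups with few fixed points}

\begin{defi} An area and orientation preserving $C^1$ diffeomorphism
$g$ of $S^2$ is called a {\bf pseudo-rotation} if it has two fixed
points $a,b$ and no other periodic point.
\end{defi}

Blowing up $a$ and $b$ to circles, we obtain a homeomorphism of a
closed annulus. Let $\tilde g$ be a lift to the universal cover
$\R\times[0,1]$, where the deck transformation $T(x,y)=(x+1,y)$
corresponds to a positive turn around $a$. We need two results of
Franks.

\begin{teo}[Franks \cite{F2,F3}]\label{rot}
If $g$ is a pseudo-rotation, there exists an irrational number $\theta$
such that the first coordinate of $\tilde g^n(w)$ is $n\theta+o(n)$ for
every $w$.
\end{teo}

We call $\theta$ the {\bf rotation number} of $\tilde g$. Now let $h$
be a homeomorphism of the open annulus isotopic to the identity, $H$ a
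lift of $h$, and $U$ a lift of an open topological disc of the annulus.
We say that $U$ {\bf returns with sign} $\sigma=\pm1$ if
$H(U)\cap U=\emptyset$ and $H^m(U)\cap T^{\sigma k}(U)\ne\emptyset$ for
some $m,k\ge1$.

\begin{teo}[Franks \cite{F1}]\label{return}
If every point is non wandering for $h$, and $H$ has discs that return
with both signs, then $h$ has a fixed point.
\end{teo}

\begin{lem}\label{angle}
Let $g$ be a pseudo-rotation with rotation number $\theta$, and let
$\varphi_n$ be quasiconformal homeomorphisms. Suppose that the maps
$g_n=\varphi_ng\varphi_n^{-1}$ converge uniformly to $R\in SO(3)$ and
that their dilatations tend to $1$. Then $R$ is a rotation of angle
$2\pi\theta$. In particular $R\ne id$.
\end{lem}

\proof Passing to a subsequence, $a_n=\varphi_n(a)$ and
$b_n=\varphi_n(b)$ converge to fixed points $a_\infty,b_\infty$ of $R$,
possibly equal. Choose $c\ne a_\infty,b_\infty$, so that also
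$R(c)\ne a_\infty,b_\infty$. After a rotation, all these points lie in
$\C$. Put
$$M_n(z)=\frac{(z-a_n)(c-b_n)}{(z-b_n)(c-a_n)},\qquad
h_n=M_ng_nM_n^{-1}.$$
Then $h_n$ fixes $0$ and $\infty$, and
\begin{equation}\label{kappa}
h_n(1)\longrightarrow\kappa=
\frac{(R(c)-a_\infty)(c-b_\infty)}{(R(c)-b_\infty)(c-a_\infty)}
\in\C^*.
\end{equation}
The images of $0,1,\infty$ have three different limits, so case b) of
theorem \ref{conv} cannot occur. Thus $h_n$ converges uniformly to
$z\mapsto\kappa z$. As $h_n$ has no trapping disc,
$\kappa=e^{2\pi i\beta}$ with $\beta\in\R$.

\medskip
Claim: $\beta-\theta\in\Z$.
\medskip

{\it Proof of the claim:} Suppose not. Choose integers $p$ and $q\ge1$
such that
$$|q\beta-p|<\tfrac18,\qquad q\cdot{\rm dist}(\theta-\beta,\Z)>2.$$
Use the covering $w\mapsto e^{2\pi iw}$ of $\C^*$, with $T(w)=w+1$.
There are lifts $H_n$ of $h_n$ that converge to $w\mapsto w+\beta$
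uniformly on compact sets. Fix $n$ so large that
$$|H_n^q(w)-w-p|<\tfrac14\quad\hbox{on}\quad U=\{|w|<\tfrac14\}.$$
A lift of $M_n\varphi_n$ commutes with $T$, and conjugates
$T^j\tilde g$ on the open strip to $H_n$ for some $j\in\Z$. Put
$\theta'=\theta+j$, let $\sigma$ be the sign of $\theta'-\beta$, and
consider the lift
$$H=T^{-p-\sigma}H_n^q$$
of $h_n^q$. On $U$ we have $|H(w)-(w-\sigma)|<\frac14$. Hence
$H(U)\cap U=\emptyset$ and $H(0)\in T^{-\sigma}(U)$, so $U$ returns
with sign $-\sigma$.

On the other hand, $H$ corresponds to a lift of $g^q$ with rotation
number $\tau=q\theta'-p-\sigma$, and
$$\sigma\tau=q|\theta'-\beta|+\sigma(q\beta-p)-1>0.$$
By Poincar\'e recurrence, $g^q$ has a recurrent point $x\ne a,b$. It is
not fixed, so it has a small disc neighborhood $V$, with closure
disjoint from $\{a,b\}$, such that $g^q(V)\cap V=\emptyset$. The orbit
of $x$ comes back to $V$ at arbitrarily large times $m$, and the lifted
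orbit has then moved by $m\tau+o(m)$. So a lift of $V$ returns with
sign $\sigma$. Its image under the conjugacy returns with sign $\sigma$
for $H$.

Every point is non wandering for $h_n^q$, because this map is conjugate
to $g^q$. By theorem \ref{return} it has a fixed point in $\C^*$. This
is a third periodic point of $g$, and the claim is proved.

\medskip
Since $\theta$ is irrational, $\kappa\ne1$, and (\ref{kappa}) shows
that $a_\infty\ne b_\infty$. Thus $M_n$ converges to a M\"obius
transformation that conjugates $R$ to
$z\mapsto e^{2\pi i\theta}z$.\fin

\begin{teo}\label{two}
Let $\G<\Difp$ be finitely generated and area preserving. If every
element other than the identity has at most two fixed points, then $\G$
is isomorphic to a subgroup of $SO(3)$.
\end{teo}

\proof An isolated fixed point of an area and orientation preserving
$C^1$ diffeomorphism of a surface has index at most $1$ (see
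\cite{Si}). By the Lefschetz formula, every $g\ne id$ in $\G$ has
exactly two fixed points, both of index $1$. A saddle of $g$ would be a
fixed point of index $-1$ of $g^2\ne id$. So there are no saddles, and
theorem \ref{lin} gives $\rho:\G\to SO(3)$.

Let $g\ne id$. If $g$ has finite order, then $\rho(g)\ne id$ by lemma
\ref{kernel}. Otherwise all the positive powers of $g$ have the same
two fixed points. Then $g$ is a pseudo-rotation, and $\rho(g)\ne id$ by
lemma \ref{angle}. Therefore $\rho$ is injective.\fin

In the analytic case this complements the following result.

\begin{teo}[Franks and Handel \cite{FH}]\label{fh}
Let $\G$ be a group of real analytic diffeomorphisms of $S^2$ that
preserve $\omega$. Suppose that $\G$ contains an element of infinite
order, with zero topological entropy and at least three periodic
points. Then $\G$ contains a non abelian free group or has an abelian
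subgroup of finite index.
\end{teo}

\begin{coro}
Let $\G$ be a finitely generated group of real analytic diffeomorphisms
of $S^2$ that preserve $\omega$. If every element of $\G$ has zero
topological entropy, then $\G$ contains a non abelian free group or has
an abelian subgroup of finite index.
\end{coro}

\proof By theorem \ref{fh} we may assume that every element of infinite
order has at most two periodic points. A non trivial element of finite
order is conjugate to a rotation, so it has two fixed points. By
theorem \ref{two}, $\G$ embeds in $SO(3)$. By the Tits alternative for
linear groups \cite{Ti}, it contains a non abelian free group or is
virtually solvable. In the second case the identity component of its
closure in $SO(3)$ is compact, connected and solvable, hence abelian,
and it meets $\G$ in a subgroup of finite index.\fin

\begin{thebibliography}{HKR}
\small
\bibitem[AK]{AK} D. V. Anosov, A. B. Katok, {\it New examples in smooth
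ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23
(1970).

\bibitem[Be]{Be} A. F. Beardon, {\it The geometry of discrete groups},
Springer, 1983.

\bibitem[Br]{Br} F. E. Brochero Mart\'{\i}nez, {\it Groups of germs of
analytic diffeomorphisms in $(\C^2,0)$}, arXiv:math/0207297.

\bibitem[Ca]{Ca} S. Cantat, {\it Sur les groupes de transformations
birationnelles des surfaces}, Ann. of Math. 174 (2011).

\bibitem[Co]{Co} J. Conejeros, {\it On periodic groups of
homeomorphisms of the 2-dimensional sphere}, Algebr. Geom. Topol. 18
(2018).

\bibitem[F1]{F1} J. Franks, {\it Generalizations of the
Poincar\'e--Birkhoff theorem}, Ann. of Math. 128 (1988); erratum, 164
(2006).

\bibitem[F2]{F2} J. Franks, {\it Recurrence and fixed points of surface
homeomorphisms}, Ergodic Theory Dynam. Systems 8* (1988).

\bibitem[F3]{F3} J. Franks, {\it Geodesics on $S^2$ and periodic points
of annulus homeomorphisms}, Invent. Math. 108 (1992).

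\bibitem[FH]{FH} J. Franks, M. Handel, {\it Some virtually abelian
subgroups of the group of analytic symplectic diffeomorphisms of a
surface}, J. Mod. Dyn. 7 (2013).

\bibitem[GM]{GM} F. W. Gehring, G. J. Martin, {\it Discrete
quasiconformal groups I}, Proc. London Math. Soc. 55 (1987).

\bibitem[GL1]{GL1} N. Guelman, I. Liousse, {\it Burnside problem for
measure preserving groups and for 2-groups of toral homeomorphisms},
Geom. Dedicata 168 (2014).

\bibitem[GL2]{GL2} N. Guelman, I. Liousse, {\it Burnside problem for
groups of homeomorphisms of compact surfaces}, Bull. Braz. Math. Soc.
48 (2017).

\bibitem[HKR]{HKR} S. Hurtado, A. Kocsard, F. Rodr\'{\i}guez Hertz,
{\it The Burnside problem for ${\rm Diff}_\omega(S^2)$}, Duke Math. J.
169 (2020).

\bibitem[Ka]{Ka} A. Katok, {\it Lyapunov exponents, entropy and
periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[LV]{LV} O. Lehto, K. I. Virtanen, {\it Quasiconformal mappings
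in the plane}, Springer, 1973.

\bibitem[MT]{MT} V. S. Matveev, M. Troyanov, {\it The Binet--Legendre
metric in Finsler geometry}, Geom. Topol. 16 (2012).

\bibitem[Ne]{Ne} M. H. A. Newman, {\it A theorem on periodic
transformations of spaces}, Quart. J. Math. 2 (1931).

\bibitem[Pe]{Pe} J. V. Pereira, {\it Global stability for holomorphic
foliations in Kaehler manifolds}, arXiv:math/0002086.

\bibitem[RS]{RS} J. C. Rebelo, A. L. Silva, {\it On the Burnside
problem in ${\rm Diff}(M)$}, Discrete Contin. Dyn. Syst. 17 (2007).

\bibitem[RoS]{RoS} G.-C. Rota, G. Strang, {\it A note on the joint
spectral radius}, Indag. Math. 22 (1960).

\bibitem[Se]{Se} J.-P. Serre, {\it Trees}, Springer, 1980.

\bibitem[Si]{Si} C. P. Simon, {\it A bound for the fixed-point index of
an area-preserving map with applications to mechanics}, Invent. Math.
26 (1974).

\bibitem[Sm]{Sm} S. Smale, {\it Diffeomorphisms of the 2-sphere}, Proc.
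Amer. Math. Soc. 10 (1959).

\bibitem[Su]{Su} D. Sullivan, {\it On the ergodic theory at infinity of
an arbitrary discrete group of hyperbolic motions}, Ann. of Math. Stud.
97 (1981).

\bibitem[Ti]{Ti} J. Tits, {\it Free subgroups in linear groups}, J.
Algebra 20 (1972).

\bibitem[Tu]{Tu} P. Tukia, {\it On two-dimensional quasiconformal
groups}, Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980).
\end{thebibliography}

\end{document}
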